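\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,euscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\gta}{{\mathfrak a}}
\newcommand{\gtg}{{\mathfrak g}}
\newcommand{\gtm}{{\mathfrak m}}
\newcommand{\gtp}{{\mathfrak p}}
\newcommand{\gtq}{{\mathfrak q}}
\newcommand{\an}{{\EuScript O}}
\newcommand{\mer}{{\EuScript M}}
\newcommand{\Aa}{{\EuScript A}}
\newcommand{\Ff}{{\EuScript F}}
\newcommand{\Ii}{{\EuScript I}}
\newcommand{\Jj}{{\EuScript J}}
\newcommand{\Kk}{{\EuScript K}}
\newcommand{\Zz}{{\EuScript Z}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Sing}{\operatorname{Sing}}
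\newcommand{\Sper}{\operatorname{Sper}}

\begin{document}

\title[Positive semidefinite analytic functions in arbitrary dimension]{Positive semidefinite analytic functions\\ on real analytic sets of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Hilbert's 17th problem for global real analytic functions: on a (global) real analytic set of dimension $n$, for instance $\R^n$, every positive semidefinite analytic function is a sum of $2^n$ squares of meromorphic functions. We deduce the real Nullstellensatz in all dimensions. Along the way we show that the field of meromorphic functions on an irreducible Stein space of dimension $n$ has cohomological $2$-dimension $n$.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

By Artin's solution of Hilbert's 17th problem, a polynomial that is nowhere negative on $\R^n$ is a sum of squares of rational functions, and by a theorem of Pfister \cite{pf} $2^n$ squares suffice. Any other class of functions raises the same two questions: a \emph{qualitative} one, on the existence of such a representation, and a \emph{quantitative} one, on its length. The latter is measured by the \emph{Pythagoras number} $p(A)$ of a ring $A$, the least number of squares that is enough to write each sum of squares of $A$. In this article we extend the theorems of Artin and Pfister to global real analytic functions.

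\subsection{Analytic functions}
A subset $X\subset\R^m$ is \emph{$C$-analytic} if it is the zero-set of an analytic function on $\R^m$. By Grauert's embedding theorem this covers all real analytic manifolds. Let $\Jj(X)$ be the ideal of the analytic functions on $\R^m$ that vanish on $X$. We endow $X$ with the coherent sheaf $\an_X:=\an_{\R^m}/\Jj(X)\an_{\R^m}$ and write $\an(X)$ for its ring of global sections. From dimension $3$ on there are positive semidefinite elements of $\an(X)$ that are not sums of squares in $\an(X)$, see \cite{frs} and the introduction of \cite{fe}. One therefore works in the total ring of fractions $\mer(X)$ of $\an(X)$, the ring of meromorphic functions. It is the product of the fields $\mer(X_i)$, where the $X_i$ are the irreducible components of $X$.

\subsection{Meromorphic functions}
For germs, the qualitative question was settled by Risler and Ruiz (see \cite[\S VIII.2]{abr}), and Benoist \cite{b1} obtained bounds of Pfister type. For global functions there are positive answers when the zero-set is discrete \cite{bks}, compact \cite{rz}, or discrete outside a compact set \cite{jw2}. Benoist \cite{b2} proved that $2^n$ squares suffice on compact subsets of an $n$-dimensional manifold. When the connected components of the zero-set are compact, uniform bounds of this kind can be globalized by the methods of \cite{abfr2}.

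Without compactness assumptions, the known results stop at dimension $2$. Non-singular surfaces were treated in \cite{br,jw1} and normal ones in \cite{adr,abfr1}. Fernando dealt with arbitrary $C$-analytic surfaces. In his statement $B(X)$ is the set of non-normal points of $X$.

\begin{thm}[{\cite[Thm.1.3]{fe}}]\label{old}
If $f$ is a positive semidefinite analytic function on a $C$-analytic surface $X$, then $g^2f$ is a sum of $10$ squares in $\an(X)$ for some $g\in\an(X)$ with $\{g=0\}\subset\{f=0\}\cup B(X)$. Moreover $p(\mer(X))\leq10$, and $p(\mer(X))\leq5$ if $X$ is coherent.
\end{thm}

Benoist \cite{b3} then reached the optimal number of $3$ squares of meromorphic functions on normal surfaces. He also showed that the field of meromorphic functions on a connected normal Stein surface has cohomological dimension $2$. In dimension $n\geq3$ even the qualitative question remained open, already for $X=\R^n$, see \cite{b2,b3}. The comparison theorem of \cite{b4} computes the \'etale cohomology of Stein algebras in all dimensions, but not that of their fields of fractions.

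\subsection{Main result}

\begin{thm}[Hilbert's 17th problem]\label{h17}
Let $X$ be a $C$-analytic set of dimension $n$ and let $f\in\an(X)$ be positive semidefinite. There exist $f_1,\ldots,f_{2^n},g_1,\ldots,g_{2^n}\in\an(X)$ such that
$$
(g_1^2+\cdots+g_{2^n}^2)\,f=f_1^2+\cdots+f_{2^n}^2,
$$
the function $g:=g_1^2+\cdots+g_{2^n}^2$ is not a zero divisor, and $\{g=0\}\subset\{f=0\}$. Consequently:
\begin{itemize}
\item[(i)] $f$ is a sum of $2^n$ squares in $\mer(X)$, and $p(\mer(X))\leq2^n$.
\item[(ii)] $g^2f$ is a sum of $2^n$ squares in $\an(X)$ if $n\leq3$, and of $4^n$ squares in general.
\end{itemize}
\end{thm}

No compactness, coherence or normality is assumed. For $n=2$, part (ii) lowers the $10$ squares of Theorem \ref{old} to $4$ and removes $B(X)$ from the zero-set of the denominator. We do not claim that $2^n$ is optimal in (i); for normal surfaces it is not \cite{b3}. However, comparing terms of lowest order at the origin gives $p(\mer(\R^n))\geq p(\R(x_1,\ldots,x_{n-1}))$, so a bound below $2^{n-1}$ would improve Pfister's bound for rational functions.

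Theorem \ref{h17} rests on an Artin--Lang property (Theorem \ref{al}) and on the following result, in which $\cd_2$ stands for the cohomological $2$-dimension.

\begin{thm}\label{stein}
If $S$ is a reduced irreducible Stein space of dimension $n$, then $\cd_2\mer(S)=n$.
\end{thm}

This was known for $n\leq2$, and in that range for all primes, see \cite{b3}. Our method uses quadratic forms and treats only the prime $2$. In deducing bounds on sums of analytic squares from cohomological dimension we follow Benoist \cite{b1,b2,b3}.

The obstacle in the non-compact case is that the singularities of $f$ may become arbitrarily bad along a single irreducible component of $\{f=0\}$, so that no fixed order of approximation along this component is enough. We overcome it in Theorem \ref{main}, a local-global principle for quadratic forms. There the order of approximation is chosen separately along each subvariety, but all approximations are made inside one coherent sheaf on which the form is already small.

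\subsection{Real Nullstellensatz}
For an ideal $\gta$ of $\an(X)$ let $\Zz(\gta)$ be its zero-set and $\widetilde{\gta}:=H^0(X,\gta\an_X)$ its saturation. Let $\sqrt[r]{\gta}$ be its real radical, the intersection of the real prime ideals that contain $\gta$. The following statement was reduced to Hilbert's 17th problem in \cite{abf} and obtained for $\dim X\leq2$ in \cite{fe}.

\begin{cor}[Real Nullstellensatz]\label{null}
For every $C$-analytic set $X$ and every ideal $\gta$ of $\an(X)$ one has $\Jj(\Zz(\gta))=\widetilde{\sqrt[r]{\gta}}$.
\end{cor}

\subsection*{Structure of the article}
Section \ref{s2} states the results that we quote and proves some lemmas on interpolation and on quadratic forms. Section \ref{s3} begins with the local-global principle. We then apply it three times, to obtain Theorems \ref{stein}, \ref{al} and \ref{h17} in this order.

\section{Preliminaries}\label{s2}

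\subsection{General terminology}\label{term}
We treat two kinds of spaces $(X,\an_X)$ together:
\begin{itemize}
\item[(C)] $X$ is a reduced irreducible Stein space.
\item[(R)] $\an_X$ is the quotient of $\an_{\R^m}$ by an arbitrary coherent sheaf of ideals, and $X$ is its support.
\end{itemize}
Put $A:=H^0(X,\an_X)$ and fix an integer $n\geq1$ such that $\dim\an_{X,x}\leq n$ for all $x\in X$. A prime ideal $\gtp$ of $A$ is \emph{fixed} if it is contained in the maximal ideal $\gtm_x$ of some $x\in X$. We write $\kappa(\gtp)$ for the residue field of a prime $\gtp$ and $\widehat{A}_\gtp$ for the completion of $A_\gtp$. In case (C) the fixed primes are the ideals of the irreducible analytic subsets $Y\subset X$, and $\kappa(\gtp)=\mer(Y)$. A family of fixed primes is \emph{locally finite} if the family of their zero-sets is so.

The following facts are standard consequences of Cartan's Theorems A and B and of Frisch's noetherianity theorem, see \cite{c,fo,fr} and \cite[\S VIII.4]{abr}.
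\begin{itemize}
\item The ring $A_{\gtm_x}$ is noetherian. The map $A_{\gtm_x}\to\an_{X,x}$ is faithfully flat and induces an isomorphism of completions.
\item If $\Ff$ is coherent and $\gtp$ is fixed, then $\Ff_\gtp:=H^0(X,\Ff)_\gtp$ is a finite $A_\gtp$-module. The functor $\Ff\mapsto\Ff_\gtp$ is exact and commutes with products by ideals and with ideal quotients. Inclusions of coherent subsheaves can be tested at the primes $\gtm_x$.
\item Increasing sequences of coherent ideals are locally stationary, and every ideal of $A$ generates a coherent sheaf. If $\gtp$ is fixed, then $H^0(X,\gtp\an_X)=\gtp$.
\item The fixed primes that are minimal over a coherent ideal form a locally finite family.
\end{itemize}
Here we say that $\gtp$ contains a coherent ideal if it contains its global sections.

\subsection{Interpolation and general position}

\begin{lem}\label{int}
Let $\Ff$ be a coherent sheaf and $\Sigma$ a locally finite family of fixed primes.
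\begin{itemize}
\item[(i)] Assume that the members of $\Sigma$ are pairwise incomparable. Given $s_\gtp\in\Ff_\gtp\otimes\widehat{A}_\gtp$ and $L_\gtp\geq1$ for each $\gtp\in\Sigma$, there are $s\in H^0(X,\Ff)$ and units $u_\gtp\in A_\gtp$ such that $s\equiv u_\gtp s_\gtp$ modulo $\gtp^{L_\gtp}(\Ff_\gtp\otimes\widehat{A}_\gtp)$. If all $\gtp\in\Sigma$ are maximal, one can take $u_\gtp=1$.
\item[(ii)] A coherent ideal contained in no member of $\Sigma$ has a global section that belongs to no member of $\Sigma$.
\item[(iii)] Given $N$, finitely many global sections of $\Ff$ generate $\Ff_\gtp$ at all the fixed primes $\gtp$ at which $\Ff_\gtp$ can be generated by $N$ elements.
\end{itemize}
\end{lem}
\begin{proof}
(i) For each $\gtp$ choose $t_\gtp\in H^0(X,\Ff)$ congruent to a unit multiple of $s_\gtp$. The locally finite product $\prod_{\gtp'\neq\gtp}\gtp'^{L_{\gtp'}}\an_X$ has a global section $c_\gtp\notin\gtp$. The sum $\sum_\gtp c_\gtp t_\gtp$ is locally finite in the coherent sheaf $\Ff/\bigcap_\gtp\gtp^{L_\gtp}\Ff$, and Theorem B lifts it to the required $s$. For maximal ideals the $s_\gtp$ themselves define a section of this quotient.

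(ii) Apply (i) to the maximal members of $\Sigma$, with $s_\gtp=1$.

(iii) Given finitely many sections, consider the primes of the indicated kind at which they fail to generate. The minimal ones are minimal over the annihilator of the cokernel, so they form a locally finite family. By (i) and Nakayama's lemma, $N$ further sections generate at all of them. This raises the least height at which generation fails, so $n+1$ rounds are enough.
\end{proof}

In case (R), applying (iii) with $N=1$ and adding up squares, we see that every coherent ideal has a global section with the same zero-set.

Let $h\in A$. A finite list of vectors of $A^N$ is \emph{free off $h$} if it is linearly independent over $\kappa(\gtp)$ for every fixed prime $\gtp$ that does not contain $h$.

\begin{lem}\label{gp}
Let $W$ be a list of $t$ vectors of $A^N$ that is free off $h$. Let $\Ff\subset\an_X^N$ be a coherent subsheaf such that $\Ff_\gtp$ is a direct summand of $A_\gtp^N$ of rank $>n+t$ for every fixed prime $\gtp\not\ni h$. Then for each $v_0\in A^N$ there is $v\in v_0+H^0(X,\Ff)$ such that $(W,v)$ is free off $h$.
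\end{lem}
\begin{proof}
By Lemma \ref{int}(iii) there are sections $s_1,\ldots,s_e$ that generate $\Ff_\gtp$ whenever $h\notin\gtp$. Let $Y:=X$ in case (C). In case (R) let $Y$ be a complexification of $(X,\an_X)$ of dimension $\leq n$ to which $h$ and all these vectors extend. The ideals of minors that express our rank hypotheses contain locally a power of $h$. Thus, after shrinking $Y$, at each $y\in Y$ with $h(y)\neq0$ the list $W(y)$ is independent and the $s_i(y)$ span a space of dimension $>n$ modulo $W(y)$. Therefore the analytic set
$$
\Big\{(y,c)\in(Y\setminus\{h=0\})\times\C^e:\ v_0(y)+\sum c_is_i(y)\in\operatorname{span}W(y)\Big\}
$$
has dimension $<e$. Its projection to $\C^e$ is a countable union of locally closed complex submanifolds of dimension $<e$, so it misses some $c\in\R^e$. Put $v:=v_0+\sum c_is_i$. By R\"uckert's Nullstellensatz, the ideal of maximal minors of $(W,v)$ contains locally a power of $h$.
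\end{proof}

\begin{lem}\label{wei}
Let $C\subset X$ be the zero-set of finitely many elements of $A$, and let $\lambda\in A$ be such that $Z:=C\cap\{\lambda=0\}$ is discrete. For each $z\in Z$ let $\nu_z,L_z$ be positive integers, with $\nu_z$ even. Then there exist $\mu\in A$ without zeros on $C\setminus Z$ and units $u_z\in\an_{X,z}$ such that $\mu\equiv u_z\lambda^{\nu_z}$ modulo $\gtm_z^{L_z}$ for each $z\in Z$.
\end{lem}
\begin{proof}
In case (R) take $\mu:=\mu_0^2+\varphi^2$, where $\mu_0\equiv\lambda^{\nu_z/2}$ modulo $\gtm_z^{L_z}$ for each $z$, and $\varphi$ is a section of $\prod_z\gtm_z^{L_z}\an_X$ with zero-set $Z$.

In case (C) remove from $C$ its isolated points that lie in $Z$, and give $C$ the reduced structure. Let $C_1$ be the union of its one-dimensional irreducible components and $C_2$ the union of the others. As $Z$ is discrete, $C_2\cap Z=\varnothing$. The ideal of $\an_C$ generated by $\lambda^{\nu_z}$ near each $z\in Z$ and by $1$ elsewhere is invertible, and it is trivial on $C_2$. Moreover $H^2(C,C_2;\Z)=H^2(C_1,C_1\cap C_2;\Z)=0$, because $C_1$ is a Stein curve and $C_1\cap C_2$ is discrete. So the Chern class of our ideal vanishes and, $C$ being Stein, the ideal has a global generator. Near each $z$ this generator is the restriction of a germ $u_z\lambda^{\nu_z}$ with $u_z\in\an_{X,z}$ a unit; put $u_z:=1$ at the removed points. Together with these germs it defines a section of $\an_X$ modulo the intersection of $\prod_z\gtm_z^{L_z}\an_X$ with the ideal of $C$. Lift this section by Theorem B.
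\end{proof}

\subsection{Quadratic forms over fields}
We use three known results on fields $F$ of characteristic $0$.
\begin{itemize}
\item[(Q1)] If all $(n+1)$-fold Pfister forms over all finite extensions of $F$ are isotropic, then $\cd_2F\leq n$.
\item[(Q2)] If $\cd_2F(\sqrt{-1})\leq n$ and $r>n$, then an $r$-fold Pfister form over $F$ that is indefinite at every ordering of $F$ is hyperbolic.
\item[(Q3)] If $F$ is the field of fractions of a complete noetherian local domain $R\supset\Q$ with residue field $\kappa$, then $\cd_2F(\sqrt{-1})\leq\dim R+\cd_2\kappa(\sqrt{-1})$.
\end{itemize}
The first two follow from the Milnor conjectures \cite{vo,ovv}. For (Q2), these give $I^{n+1}F(\sqrt{-1})=0$, so $I^{n+1}F$ is torsion free \cite[\S35]{ekm}, and Pfister's local-global principle applies. Statement (Q3) is M.~Artin's bound \cite[Exp.XIX, \S6]{sga}, applied to the strict henselization of a power series ring over which $R$ is finite, combined with the Hochschild--Serre spectral sequence.

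\subsection{Quadratic forms over rings}
Given a symmetric bilinear form $b$, we write $q(v):=b(v,v)$. A \emph{hyperbolic pair} is a pair $(y,y^*)$ with $q(y)=q(y^*)=0$ and $b(y,y^*)=1$. Recall that in a non-degenerate space of Witt index $w$ over a field, the orthogonal of $t$ vectors contains $w-t$ mutually orthogonal hyperbolic pairs.

The next lemma is a splitting theorem of the kind proved by Ojanguren \cite{oj}, and the transitivity argument in its proof is classical (compare \cite{mkv}). We give the details because we need degenerate forms and the exact bound.

\begin{lem}\label{split}
Let $B$ be a noetherian $\Q$-algebra of dimension $\leq d$ and $P$ a finitely generated projective $B$-module with a symmetric bilinear form $b$, possibly degenerate. Assume that $P\otimes\kappa(\gtq)$ contains $d+1$ mutually orthogonal hyperbolic pairs for every prime $\gtq$ of $B$. Then $P$ contains a hyperbolic pair.
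\end{lem}
\begin{proof}
By Hensel's lemma, a hyperbolic pair modulo an ideal lifts to the completion along this ideal. In particular we may assume that $B$ is reduced. Then there is a non-zero divisor $s$ such that $P[1/s]$ contains mutually orthogonal hyperbolic pairs $(e_i,e_i^*)$, $0\leq i\leq d$. Let $P_0\subset P[1/s]$ be their orthogonal complement. If $s$ is a unit, as happens for $d=0$, we are done. Otherwise $P/sP$ contains a hyperbolic pair by induction on $d$. Lift it to the $s$-adic completion $\widehat{P}=P\otimes\widehat{B}$, and let $\widehat{y}$ be its first vector.

The ring $C:=\widehat{B}[1/s]$ has dimension $<d$. Hence:
\begin{itemize}
\item[($*$)] Given $c,c_1,\ldots,c_d\in C$, there are $t_i\in C$ such that $(c_1+t_1c,\ldots,c_d+t_dc)$ and $(c,c_1,\ldots,c_d)$ have the same radical.
\end{itemize}
Indeed, choose each $c_i+t_ic$ outside those minimal primes of the preceding elements that do not contain $c$.

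For $u\in\{e_i,e_i^*\}$ and $w\in P\otimes C$ orthogonal to $e_i$ and $e_i^*$, consider the Eichler isometry
$$
T(u,w):\ y\mapsto y+b(y,w)u-b(y,u)w-\tfrac12q(w)b(y,u)u,
$$
whose inverse is $T(u,-w)$. We claim: \emph{a product of such isometries takes $\widehat{y}$ to $e_0$.}

Write $\widehat{y}=\sum_i(\xi_ie_i+\eta_ie_i^*)+\zeta$ with $\zeta\in P_0\otimes C$. There is $w\in P_0\otimes C$ such that the row $(\xi,\eta,b(\zeta,w))$ is unimodular. The map $T(e_i,tw)$ fixes $\eta$ and, modulo the ideal $(\eta)$, only adds $t\,b(\zeta,w)$ to $\xi_i$. By ($*$) we may thus assume that $(\xi,\eta)$ is unimodular. For $i\neq j$ we also have the moves
\begin{align*}
T(e_i,te_j^*)&:\quad\xi_i\mapsto\xi_i+t\xi_j,\quad\eta_j\mapsto\eta_j-t\eta_i,\\
T(e_i,te_j)&:\quad\xi_i\mapsto\xi_i+t\eta_j,\quad\xi_j\mapsto\xi_j-t\eta_i.
\end{align*}
Moves of the first type preserve the ideal $(\xi)$. By ($*$) they make $(\eta_1,\ldots,\eta_d)$ unimodular modulo $(\xi)$, and then $\eta\equiv(1,0,\ldots,0)$ modulo $(\xi)$. Next add multiples of $\xi_0$ to $\xi_1,\ldots,\xi_d$ so that $(\xi_1,\ldots,\xi_d)$ has the same radical as $(\xi)$. The congruence for $\eta$ persists, so $(\eta_0,\xi_1,\ldots,\xi_d)$ is unimodular. By ($*$) and moves of the second type we make $(\xi_1,\ldots,\xi_d)$ unimodular, and by moves of the first type we get $\xi_0=1$. Our vector is now $e_0+\eta_0e_0^*+w'$ with $w'$ orthogonal to $e_0$ and $e_0^*$. Being isotropic, it equals $T(e_0^*,-w')e_0$. This proves the claim.

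Write accordingly $\widehat{y}=T(u_1,w_1)\cdots T(u_l,w_l)e_0$. As $B[1/s]$ is $s$-adically dense in $C$, we can replace the $w_j$ by close vectors of $P[1/s]$ with the same orthogonality properties. We obtain an isotropic $y\in P[1/s]$ with $b(y,P[1/s])=B[1/s]$ and $y-\widehat{y}\in s\widehat{P}$. Then $y\in P[1/s]\cap\widehat{P}=P$. The ideal $b(y,P)$ contains a power of $s$ and is comaximal with $s$, so $b(y,y')=1$ for some $y'\in P$. The pair $(y,y'-\frac12q(y')y)$ is hyperbolic.
\end{proof}

\subsection{Real spectra}
In case (R) we use the following results from \cite[Ch.VII, Ch.VIII]{abr}. Let $\gtp$ be a fixed prime.
\begin{itemize}
\item[(S1)] The ring $A_\gtp$ is excellent. Consequently the closure of a constructible subset of $\Sper A_\gtp$, which consists of the specializations of its points, is constructible \cite[\S VIII.4, \S VII.6]{abr}.
\item[(S2)] If $f_1,\ldots,f_r\in A$ are positive at a point of $\Sper A$ that specializes to some $x\in X$, then they are simultaneously positive at some point of $X$. Indeed, such a point of $\Sper A$ lifts to the completion of $A_{\gtm_x}$ \cite[\S VII.3]{abr}, hence to $\an_{X,x}$, and the Artin--Lang property holds for germs \cite[\S VIII.2]{abr}.
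\item[(S3)] By the Jacobian criterion there is $j\in A\setminus\gtp$ such that $(A/\gtp)_{\gtm_x}$ is regular at each zero $x$ of $\gtp$ with $j(x)\neq0$. For such an $x$, some ordering of $\kappa(\gtp)$ specializes to $x$.
\end{itemize}

\subsection{The Oka principle}

\begin{thm}[{Forstneri\v{c} \cite[Thm.2.1, Cor.1.2(b)]{fn}}]\label{oka}
Let $\pi:Y\to S$ be a holomorphic map of a reduced finite-dimensional complex space onto a reduced irreducible Stein space. Let $S_0\supset\Sing(S)$ be a closed analytic subset such that, over $S\setminus S_0$, the map $\pi$ is a holomorphic fiber bundle whose fiber is a complex homogeneous manifold. If $\pi$ has a continuous section that is holomorphic near $S_0$, then it has a holomorphic section.
\end{thm}

\section{Proof of Theorem \ref{h17}}\label{s3}

\subsection{Approximate zeros of a quadratic form}
We keep the setting of \S\ref{term}, in either case (C) or (R). Let $Q$ be a symmetric $N\times N$ matrix over $A$ with $N\geq2^{n+1}$, and put $b(v,w):=v^tQw$ and $q(v):=b(v,v)$. Let $h\in A$ be a non-zero divisor that belongs to every fixed prime containing $\det Q$. We assume:
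\begin{itemize}
\item[(L)] \emph{For every fixed prime $\gtp\ni h$ and every prime $\gtq\not\ni h$ of $\widehat{A}_\gtp$, the form $q$ has Witt index $\geq2^n$ over $\kappa(\gtq)$.}
\end{itemize}

\begin{thm}[Local-global principle]\label{main}
There exist a vector $v\in A^N$, free off $h$, and a symmetric matrix $E$ with entries in $hA$ such that $q(v)=(Qv)^tE(Qv)$.
\end{thm}

The role of this identity comes from an explicit case of Tougeron's implicit function theorem \cite{to}. Let $D$ be a list of $s$ vectors, seen as an $N\times s$ matrix. Put $\gamma:=D^tQv$ and $G:=D^tQD$, and let $b(v,D)$ be the ideal generated by the entries of $\gamma$. Suppose that $q(v)=\gamma^tE\gamma$ over some $A$-algebra, where $E$ is symmetric and divisible by $h$. The series
\begin{equation}\label{series}
M:=\sum_{j\geq1}(-1)^j\binom{1/2}{j}E(GE)^{j-1}
\end{equation}
is symmetric and satisfies $E+2M+MGM=0$, so formally $q(v+DM\gamma)=0$. Let $M_\nu$ be the sum of its first $\nu$ terms and $\theta_\nu:=M_\nu\gamma$. Then
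\begin{equation}\label{newton}
\theta_{\nu+1}\equiv\theta_\nu\quad\text{and}\quad q(v+D\theta_\nu)\equiv0\pmod{h^\nu}.
\end{equation}
The entries of $\theta_\nu$ lie in the product of $b(v,D)$ with the ideal generated by the entries of $E$.

In the situation of Theorem \ref{main} we may take for $D$ the identity matrix $I$. The series \eqref{series} then converges near $\{h=0\}$ to a matrix divisible by $h$, and
\begin{equation}\label{exact}
q\big((I+MQ)v\big)=0\quad\text{on a neighborhood of }\{h=0\}.
\end{equation}

\subsection{Raising the order of approximation}
A coherent ideal is \emph{admissible} if it contains a power of $h$ near each point; the exponent need not be bounded on $X$. A \emph{block} is a triple $(v,D,\Jj)$ formed by a vector $v\in A^N$, a finite list $D$ of vectors of $A^N$ and an admissible ideal $\Jj$. It is \emph{good} at a fixed prime $\gtp$ if
$$
\Jj_\gtp\subset b(v,D)_\gtp\quad\text{and}\quad q(v)\in h\Jj_\gtp^2.
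$$
Equivalently, $\gtp$ does not contain the coherent ideal
$$
\Aa(v,D,\Jj):=\big(b(v,D)\an_X:\Jj\big)\cap\big(h\Jj^2:q(v)\big).
$$

\begin{lem}\label{acc}
Let $\Sigma$ be a locally finite family of fixed primes containing $h$, and let $(v,D,\Jj)$ be a block that is good at all of them. For every admissible ideal $\Ii$ there exist an $A$-linear combination $w$ of $v$ and $D$, and $\lambda\in A$ outside every member of $\Sigma$, such that
$$
q(w)\in H^0(X,\Ii)\quad\text{and}\quad\lambda\Jj\subset b(w,D)\an_X.
$$
\end{lem}
\begin{proof}
We may assume $\Ii\subset h\Jj$. By Lemma \ref{int}(ii) there is a section $a$ of $\Aa(v,D,\Jj)$ outside every member of $\Sigma$. By Theorem B we have $a^3q(v)\in h\,b(v,D)^2$. So \eqref{newton} provides vectors $\theta_\nu$ with entries in $h\,b(v,D)A[1/a]$.

Consider the coherent ideal $\Ii':=\bigcup_e(\Ii:a^e)$. On an open set where $h^\nu\in\Ii$, write $\theta_\nu=\theta/a^e$ with $\theta\in A^s$ and define
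$$
\Kk:=\{(c,\delta)\in\an_X\oplus\an_X^s:\ a^e\delta-c\,\theta\in\Ii'\an_X^s\}.
$$
By \eqref{newton} this does not depend on the choices, so $\Kk$ is a coherent sheaf on $X$. Its projection to $\an_X$ contains locally a power of $a$. By Lemma \ref{int}(ii) and Theorem B, $\Kk$ has a global section $(c,\delta)$ with $c$ outside every member of $\Sigma$.

Put $w_0:=cv+D\delta$ and let $\gtp\in\Sigma$. Both $a$ and $c$ are units of $A_\gtp$, and $w_0\equiv c(v+D\theta_\nu)$ modulo $\Ii_\gtp$ for large $\nu$. Hence $q(w_0)\in\Ii_\gtp$. Also $D^tQw_0\equiv cD^tQv$ modulo $h\,b(v,D)_\gtp$, so $b(w_0,D)_\gtp=b(v,D)_\gtp\supset\Jj_\gtp$ by Nakayama's lemma. By Lemma \ref{int}(ii) the ideal $(\Ii:q(w_0))\cap(b(w_0,D)\an_X:\Jj)$ has a section $\lambda_0$ outside every member of $\Sigma$. Take $w:=\lambda_0w_0$ and $\lambda:=\lambda_0^2$.
\end{proof}

\subsection{Constructing good blocks}
For a list $U$ of vectors of $A^N$, let $U^\perp\subset\an_X^N$ be the coherent subsheaf of the vectors orthogonal to $U$. If $U$ has $r$ members and is free off $h$, then $U^\perp_\gtp$ is a direct summand of rank $N-r$ at each fixed prime $\gtp\not\ni h$.

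\begin{prop}\label{blocks}
Let $1\leq k\leq n$ and let $U$ be a list of
$$
r\leq(2^n-n)-(2^k-k)
$$
vectors that is free off $h$. Let $\Sigma$ be a locally finite family of fixed primes of height $\leq k$ containing $h$. Then there exists a block $(v,D,\Jj')$ such that:
\begin{itemize}
\item[(i)] $D$ has $2^{k-1}$ members, and $v$ and $D$ are orthogonal to $U$.
\item[(ii)] The list $(U,v,D)$ is free off $h$.
\item[(iii)] The block is good at each member of $\Sigma$. If $k=n$, it is good at every fixed prime containing $h$.
\end{itemize}
\end{prop}
\begin{proof}
Call a list $(a_1,\ldots,a_j)$ of elements of $A$ \emph{proper} if, for each $I\subset\{1,\ldots,j\}$, every fixed prime that contains $h$ and all $a_i$ with $i\in I$ has height $\geq|I|+1$. The empty list is proper, since $h$ is not a zero divisor. For a proper list, let $\Lambda(a_1,\ldots,a_j)$ be the family of those primes for which equality holds for some $I$. They are minimal over the corresponding ideals, so this family is locally finite. The list $(a_1,\ldots,a_j,a)$ is proper if and only if $a$ belongs to no member of $\Lambda(a_1,\ldots,a_j)$.

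We argue by induction on $k$, in six steps. For $k=1$ the lists constructed in the first two steps are empty and $\Jj=\an_X$.

\smallskip
\noindent{\sc Step 1.} \emph{Mutually orthogonal blocks in lower codimension.} For $i=1,\ldots,k-1$ we construct a block $(v_i,D_i,\Jj_i)$, with $2^{i-1}$ vectors in $D_i$, and a function $a_i$. Write $U_i:=(U,v_1,D_1,\ldots,v_i,D_i)$, a list of $r+2^i+i-1$ vectors. For $1\leq i<k$ we have
$$
(2^{i-1}+i-2)+(2^i-i)=3\cdot2^{i-1}-2\leq2^k-k.
$$
So case $i$ of the proposition applies to $U_{i-1}$ and to the family $\Lambda(a_1,\ldots,a_{i-1})$. Let $(v_i,D_i,\Jj_i)$ be the resulting block. By Lemma \ref{int}(ii) choose a section $a_i$ of $\Aa(v_i,D_i,\Jj_i)$ outside every member of that family.

In the end the $k-1$ blocks are mutually orthogonal, $U_{k-1}$ is free off $h$, and $(a_1,\ldots,a_{k-1})$ is proper. The $i$th block is good at every fixed prime that does not contain $a_i$.

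\smallskip
\noindent{\sc Step 2.} \emph{A coherent sheaf on which $q$ is small.} Put $\Jj:=\Jj_1\cdots\Jj_{k-1}$ and $\Ii:=h\Jj^2$. For $i=1,\ldots,k-1$ in turn, apply Lemma \ref{acc} to the $i$th block, the ideal $h\Jj^4$ and the family $\Lambda(\lambda_1,\ldots,\lambda_{i-1},a_{i+1},\ldots,a_{k-1})$. This is allowed because, by properness, no member of this family contains $a_i$. We obtain a combination $w_i$ of $v_i$ and $D_i$, and a function $\lambda_i$ that can replace $a_i$ in our proper list. Thus $(\lambda_1,\ldots,\lambda_{k-1})$ is proper and
\begin{equation}\label{wi}
q(w_i)\in H^0(X,h\Jj^4),\qquad\lambda_i\Jj\subset b(w_i,D_i)\an_X.
\end{equation}
As the $w_i$ are mutually orthogonal, the sheaf $\Ff:=\sum_i\an_Xw_i+\Ii U^\perp\subset U^\perp$ satisfies
\begin{equation}\label{small}
b(\Ff,\Ff)\subset\Ii.
\end{equation}

If $k<n$, replace $\Sigma$ by the family of its maximal members, which is harmless since goodness passes to smaller primes. If $k=n$, replace $\Sigma$ by the family of all fixed primes that contain $h,\lambda_1,\ldots,\lambda_{n-1}$. These have height $n$, so they are the ideals $\gtm_z$, where $z$ runs over the discrete set $Z:=\{h=\lambda_1=\cdots=\lambda_{n-1}=0\}$.

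\smallskip
\noindent{\sc Step 3.} \emph{Exact formal zeros inside $\Ff$.} Fix $\gtp\in\Sigma$. Let $R:=\widehat{A}_\gtp$, with maximal ideal $\gtm$, and let a subscript $R$ denote localization at $\gtp$ followed by extension to $R$. The ring $R[1/h]$ has dimension $\leq n-1$, and the module $(U_{k-1}^\perp)_R[1/h]$ is projective. By (L), each of its fibers contains at least
$$
2^n-(r+2^{k-1}+k-2)\geq n+2^{k-1}-2k+2\geq n
$$
mutually orthogonal hyperbolic pairs. So it contains a hyperbolic pair, by Lemma \ref{split}. Multiplying by a large power of $h$ we obtain
$$
y,y^*\in(\Ii U_{k-1}^\perp)_R\quad\text{with}\quad q(y)=q(y^*)=0,\quad b(y,y^*)=h^\ell,\quad\ell\geq1.
$$

By \eqref{wi} we have $\lambda_i^2q(w_i)\in\Ii_R\,b(w_i,D_i)^2$. Apply \eqref{newton} over $R[1/\lambda_i]$ and clear denominators. For a large even integer $\nu$, the same for all $i$, we get vectors
$$
w_i'=\lambda_i^\nu w_i+D_i\tau_i\quad\text{with}\quad q(w_i')\in h^\ell R,
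$$
where $\tau_i$ has entries in $\Ii_R$. The $w_i'$ are mutually orthogonal, and they are orthogonal to $y$ and $y^*$. Given units $u_1,\ldots,u_{k-1}$ of $R$, define
$$
\xi:=\sum_iu_iw_i'+y-\frac{\sum_iu_i^2q(w_i')}{2h^\ell}\,y^*.
$$
Then
\begin{equation}\label{xi}
q(\xi)=0,\qquad b(\xi,y^*)=h^\ell,\qquad\xi=\sum_iu_i\lambda_i^\nu w_i+\delta_\gtp\ \text{ with }\ \delta_\gtp\in(\Ii U^\perp)_R.
\end{equation}

By properness, no prime strictly contained in $\gtp$ contains $h$ and all the $\lambda_i$. So there is $e\geq1$ with
\begin{equation}\label{prim}
\gtm^e\subset(h,\lambda_1^{\nu+1},\ldots,\lambda_{k-1}^{\nu+1})R.
\end{equation}
Put $c:=e\ell$ and $L:=2c+1$. The integers $\ell,\nu,e,c,L$ depend on $\gtp$, but not on the units $u_i$.

\smallskip
\noindent{\sc Step 4.} \emph{Globalization.} We choose $\mu_1,\ldots,\mu_{k-1}\in A$ and global sections $\delta,d$ of $\Ii U^\perp$ such that for each $\gtp\in\Sigma$, and suitable units $u,u_i$ of $R$,
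\begin{equation}\label{cong}
\mu_i\equiv uu_i\lambda_i^\nu\ \text{ mod }\gtm^L,\qquad\delta\equiv u\delta_\gtp\ \text{ and }\ d\equiv uy^*\ \text{ mod }\gtm^L(\Ii U^\perp)_R.
\end{equation}
If $k<n$, take $u_i:=1$ and apply Lemma \ref{int}(i) to the sheaf $\an_X^{k-1}\oplus\Ii U^\perp\oplus\Ii U^\perp$.

If $k=n$, take $u:=1$ and choose the $\mu_i$ first, one after another. To get $\mu_i$, apply Lemma \ref{wei} to $\lambda_i$ and to the common zero-set of $h$, $\mu_1\lambda_1,\ldots,\mu_{i-1}\lambda_{i-1}$ and $\lambda_{i+1},\ldots,\lambda_{n-1}$. Replacing $\lambda_i$ by $\mu_i\lambda_i$ creates no new common zeros, so
\begin{equation}\label{nonew}
\{h=\mu_1\lambda_1=\cdots=\mu_{n-1}\lambda_{n-1}=0\}=Z.
\end{equation}
This fixes the units $u_i$, hence the vectors $\delta_\gtp$, and Lemma \ref{int}(i) provides $\delta$ and $d$.

In both cases define
$$
v:=\sum_i\mu_iw_i+\delta\in H^0(X,\Ff),\qquad D:=(D_1,\ldots,D_{k-1},d),\qquad\Jj':=\Jj\prod_{\gtp\in\Sigma}\gtp^{c(\gtp)}.
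$$
The product is locally finite and $h\in\gtp$ for each $\gtp\in\Sigma$, so $\Jj'$ is admissible. Property (i) holds.

\smallskip
\noindent{\sc Step 5.} \emph{The block satisfies} (iii). Let $\gtp\in\Sigma$. By faithful flatness it is enough to check goodness over $R$, where $\Jj'_R=\gtm^c\Jj_R$. We have $\xi\in\Ff_R$ and $v-u\xi\in\gtm^L\Ff_R$. So \eqref{small} and \eqref{xi} give
$$
q(v)\in\gtm^L\Ii_R\subset h(\gtm^c\Jj_R)^2.
$$
Put $\gtg:=b(v,D)R$ and $T:=(\Jj_R+\gtg)/\gtg$. It remains to prove that $\gtm^cT=0$. For each $d'\in D_i$ we have $b(v,d')\equiv\mu_ib(w_i,d')$ modulo $\Ii\subset h\Jj$. By \eqref{wi} this yields
\begin{equation}\label{T}
\mu_i\lambda_iT\subset hT\qquad(1\leq i<k).
\end{equation}
As $L>e$, \eqref{prim}, \eqref{cong} and Nakayama's lemma show that $\gtm^e$ is contained in the ideal generated by $h$ and the $\mu_i\lambda_i$. Hence $\gtm^eT\subset hT$. Moreover $b(v,d)\equiv u^2h^\ell$ modulo $\gtm^L$ and $b(v,d)T=0$, so $h^\ell T\subset\gtm^LT$. Altogether
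$$
\gtm^cT=\gtm^{e\ell}T\subset h^\ell T\subset\gtm^LT.
$$
Since $L>c$, Nakayama's lemma gives $\gtm^cT=0$.

If $k=n$, we must also check goodness at $\gtm_x$ for $x\in\{h=0\}\setminus Z$. There $\Jj'=\Jj$, and $q(v)\in h\Jj^2$ by \eqref{small}. The inclusions \eqref{T} hold over $\widehat{A}_{\gtm_x}$ for the same reason as above, and some $\mu_i\lambda_i$ is a unit by \eqref{nonew}. Hence $T=hT$, so $T=0$.

\smallskip
\noindent{\sc Step 6.} \emph{General position.} Adding sections of $h\Jj'^2U^\perp$ to $v$ and to the members of $D$ preserves (i). By Nakayama's lemma it also preserves goodness at primes containing $h$. At fixed primes not containing $h$, the sheaf $h\Jj'^2U^\perp$ is a direct summand of rank $N-r$. The bound on $r$ gives $2r+2^{k-1}\leq2^{n+1}-2n$, so $N-r>n+r+2^{k-1}$. We may thus apply Lemma \ref{gp} to $v$ and to the members of $D$, one at a time, and obtain (ii).
\end{proof}

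\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{blocks} with $k=n$ and $U$ empty. Let $\gtg\supset b(v,D)$ be the ideal generated by the entries of $Qv$. At the fixed primes containing $h$ we have $q(v)\in h\gtg^2$, because the block is good there. At the other fixed primes $h\gtg^2$ is the unit ideal, because $v$ is free off $h$ and $Q$ is invertible there. As $h\gtg^2$ is finitely generated, Theorem B gives $q(v)\in h\gtg^2$ in $A$, which is the assertion.
\end{proof}

\subsection{Meromorphic functions on Stein spaces}

\begin{proof}[Proof of Theorem \ref{stein}]
Global functions $z_1,\ldots,z_n$ that are coordinates at a regular point give a symbol $\{z_1,\ldots,z_n\}$ modulo $2$ that remains non-zero over $\C((z_1))\cdots((z_n))$. Hence $\cd_2\mer(S)\geq n$.

We prove the opposite inequality by induction on $n$, the case $n=0$ being clear. Each finite extension of $\mer(S)$ is the field of meromorphic functions of an irreducible analytic covering of $S$, which is again Stein of dimension $n$. By (Q1) it is therefore enough to show that every $(n+1)$-fold Pfister form $q$ over $\mer(S)$ is isotropic.

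We may assume that the matrix $Q$ of $q$, of size $N=2^{n+1}$, has entries in $A:=\an(S)$. Let $h\neq0$ be a multiple of $\det Q$ that vanishes on $\Sing(S)$, and put $S_0:=\{h=0\}$. If $\gtp\ni h$ is a fixed prime, then $\cd_2\kappa(\gtp)\leq n-\hgt\gtp$ by induction. By (Q3) we get $\cd_2\kappa(\gtq)\leq n$ for each prime $\gtq$ of $\widehat{A}_\gtp$, so (L) holds by (Q2). Let $v$ be given by Theorem \ref{main}. It has no zeros outside $S_0$.

Let $Y$ be the reduced complex space of the pairs $(x,\Gamma)\in S\times\C^{N\times N}$ such that
$$
q_x\big((I+h(x)\Gamma)v(x)\big)=0
$$
and at least one of $(I+h(x)\Gamma)v(x)$ and $\det(I+h(x)\Gamma)$ is non-zero. It is an open subset of an analytic set. By \eqref{exact} the projection $Y\to S$ has the holomorphic section $MQ/h$ near $S_0$.

Over $S\setminus S_0$ the conditions say that $I+h(x)\Gamma$ takes $v(x)$ to a non-zero isotropic vector. Completing $v$ locally to a basis and choosing a local orthonormal basis for $q$, we see that $Y$ is a holomorphic fiber bundle there, with fiber
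$$
\Big\{w\in\C^N\setminus\{0\}:\ \sum w_i^2=0\Big\}\times\C^{N(N-1)}.
$$
This manifold is homogeneous under $SO_N(\C)\times\C^{N(N-1)}$. It has the homotopy type of the Stiefel manifold of $2$-frames in $\R^N$, so it is $(N-3)$-connected. The manifold $S\setminus S_0$ has real dimension $2n$, and $N-3\geq2n-1$. By obstruction theory our section, restricted to a smaller neighborhood of $S_0$, extends continuously to $S$. Theorem \ref{oka} now yields a holomorphic section $\Gamma$, and $(I+h\Gamma)v\in A^N$ is a non-trivial zero of $q$.
\end{proof}

\begin{cor}\label{vcd}
In case {\rm(R)}, let $\gtp$ be a fixed prime and $\gtq$ a prime of $\widehat{A}_\gtp$. Then $\cd_2\kappa(\gtq)(\sqrt{-1})\leq n$.
\end{cor}
\begin{proof}
Pick $x$ with $\gtp\subset\gtm_x$ and put $d:=\dim(A/\gtp)_{\gtm_x}$, so that $d+\hgt\gtp\leq n$. By (Q3) it is enough to show that $\cd_2\kappa(\gtp)(\sqrt{-1})\leq d$. The field $\kappa(\gtp)(\sqrt{-1})$ is the residue field of a prime $\gtp'$ of $\an(\R^m)\otimes\C$ that vanishes at $x$ and has dimension $d$ there. This ring is the filtered union of the rings $\an(\Omega)$, where $\Omega$ runs over the connected Stein open neighborhoods of $\R^m$ in $\C^m$.

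The prime $\gtp'\cap\an(\Omega)$ is the ideal of an irreducible analytic set $S_\Omega\subset\Omega$ through $x$. For small $\Omega$ it contains generators of $\gtp'$ at $x$, so $\dim S_\Omega\leq d$. Thus $\kappa(\gtp')$ is a filtered union of fields $\mer(S_\Omega)$, each with $\cd_2\leq d$ by Theorem \ref{stein}. Hence $\cd_2\kappa(\gtp')\leq d$.
\end{proof}

\subsection{Orderings and real points}

\begin{thm}[Artin--Lang property]\label{al}
In case {\rm(R)}, let $\gtp_0$ be a fixed prime and let $f_1,\ldots,f_r\in A$ be positive in an ordering $\alpha$ of $\kappa(\gtp_0)$. Then $f_1,\ldots,f_r$ are simultaneously positive at some point of the zero-set of $\gtp_0$.
\end{thm}
\begin{proof}
Replacing $\an_X$ by $\an_X/\gtp_0\an_X$, we may assume that $A$ is a domain and $\gtp_0=0$. We argue by induction on $n:=\max_x\dim\an_{X,x}$. If $n=0$, then $A=\R$ and there is nothing to prove. Let $n\geq1$ and suppose that no point as in the statement exists. Adding copies of $1$ to the list, we assume $r>n$. Put
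$$
q:=\langle1,f_1\rangle\otimes\cdots\otimes\langle1,f_r\rangle,\qquad h:=f_1\cdots f_r.
$$

\noindent{\sc Step 1.} \emph{Condition {\rm(L)} holds.} Let $\gtp$ and $\gtq$ be as in (L). By Corollary \ref{vcd} and (Q2), it is enough to show that no ordering of $\kappa(\gtq)$ makes all the $f_i$ positive. Suppose that one does. As $\widehat{A}_\gtp$ is henselian, this ordering specializes to an ordering of $\kappa(\gtp)$. So the closure of $\{f_1>0,\ldots,f_r>0\}$ in $\Sper A_\gtp$ meets $\Sper\kappa(\gtp)$. By (S1) it contains a non-empty subset $\{g_1>0,\ldots,g_t>0\}$ of $\Sper\kappa(\gtp)$, with $g_l\in A$.

Take $j$ as in (S3). Since $\gtp\neq0$, the induction hypothesis provides a zero $x$ of $\gtp$ at which $g_1,\ldots,g_t$ and $j^2$ are positive. By (S3) some ordering $\beta$ of $\kappa(\gtp)$ specializes to $x$. The $g_l$ are positive at $\beta$, so $\beta$ is a specialization of a point of $\Sper A$ at which all the $f_i$ are positive. This point specializes to $x$, and (S2) contradicts our assumption.

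\smallskip
\noindent{\sc Step 2.} \emph{Conclusion.} Let $v\neq0$ and $E$ be given by Theorem \ref{main}. Over the real closure of $\alpha$ the diagonal matrix $Q$ is positive definite, and the non-zero vector $w:=Q^{1/2}v$ satisfies $w^tw=w^t(Q^{1/2}EQ^{1/2})w$. So the symmetric matrix $Q^{1/2}EQ^{1/2}$ has an eigenvalue $\geq1$. Therefore
$$
f_0:=2\operatorname{tr}\big((QE)^2\big)-1\in A
$$
is positive in $\alpha$. On the other hand $f_0=-1$ on $\{h=0\}$, so at each point of $X$ one of $f_0,f_1,\ldots,f_r$ is negative.

A partition of unity and Whitney's approximation theorem give strictly positive analytic functions $s_i$ such that $\sum_{i=0}^rs_if_i<0$ on $X$. An element of $A$ that is strictly positive on $X$ is the square of a unit. Hence $\sum_{i=0}^rs_if_i$ is both negative and positive in $\alpha$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{null}]
The elements of $\widetilde{\sqrt[r]{\gta}}$ clearly vanish on $\Zz(\gta)$. Conversely, let $f$ vanish on $\Zz(\gta)$ and let $x\in X$. If a real prime $\gtp$ with $\gta\subset\gtp\subset\gtm_x$ did not contain $f$, then Theorem \ref{al}, applied to $f^2$, would give a point of $\Zz(\gta)$ at which $f\neq0$. Thus $f$ lies in the real radical of $\gta A_{\gtm_x}$, which is $\sqrt[r]{\gta}A_{\gtm_x}$. As this holds for all $x$, the function $f$ is a section of $\sqrt[r]{\gta}\,\an_X$.
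\end{proof}

\subsection{Proof of Theorem \ref{h17}}
The case $n=0$ is trivial, so let $n\geq1$. For a vector $w$ we write $|w|^2$ for the sum of the squares of its entries.

\smallskip
\noindent{\sc Step 1.} \emph{We may assume that $f$ is not a zero divisor.} Let $X'$ be the union of the irreducible components of $X$ on which $f$ is not identically zero. Suppose that the $f_i$ and $g_i$ have been found on $X'$, and extend them to $X$. Let $\psi\in\an(X)$ vanish on $X'$, but not identically on any other component. Then the functions $ff_1,\ldots,ff_{2^n}$ and $fg_1+\psi,fg_2,\ldots,fg_{2^n}$ have the required properties on $X$.

\smallskip
\noindent{\sc Step 2.} \emph{A solution near $\{f=0\}$.} Put $h:=f$ and consider the $(n+1)$-fold Pfister form $q(y,z):=|y|^2-f|z|^2$, where $y$ and $z$ have $2^n$ entries each. Let $\gtp$ and $\gtq$ be as in (L). An ordering of $\kappa(\gtq)$ restricts to an ordering of the residue field of the fixed prime $\gtq\cap A$. So $f$ is positive in it, by Theorem \ref{al}. By Corollary \ref{vcd} and (Q2), $q$ is hyperbolic over $\kappa(\gtq)$, and (L) holds.

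Theorem \ref{main} and \eqref{exact} now provide analytic vectors $y,z$ on an open neighborhood $W$ of $\{f=0\}$ such that $|y|^2=f|z|^2$. Shrinking $W$ so that $I+MQ$ is invertible, we see that $(y,z)$ has no zero on $W\setminus\{f=0\}$. By the equation, neither $y$ nor $z$ has a zero there.

\smallskip
\noindent{\sc Step 3.} \emph{A global solution.} We interpolate and absorb a positive unit, as in \cite{abfr1,fe}. Let $\Aa$ be the coherent ideal that equals $f|y|^2\an_X=f^2|z|^2\an_X$ on $W$ and $\an_X$ outside $\{f=0\}$. By Theorem B there are global vectors $y',z'$ that are congruent to $y,z$ modulo $\Aa$ on $W$. Let $\varphi$ be a global section of $\Aa$ whose zero-set is $\{f=0\}$. As $\dim X<2^n$, the maps $y'/\varphi$ and $z'/\varphi$ from $X\setminus\{f=0\}$ to $\R^{2^n}$ are not surjective. Subtracting suitable constant vectors multiplied by $\varphi$, we may therefore assume that $y'$ and $z'$ have no zeros outside $\{f=0\}$.

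On $W$ the congruences give analytic functions $\rho_1,\rho_2$ with
$$
|y'|^2=(1+f\rho_1)|y|^2\quad\text{and}\quad|z'|^2=(1+f\rho_2)|z|^2.
$$
Define $u:=(1+f\rho_2)/(1+f\rho_1)$ near $\{f=0\}$ and $u:=f|z'|^2/|y'|^2$ outside $\{f=0\}$. The two definitions agree where both apply, and $u\in\an(X)$ is strictly positive. Thus
$$
|z'|^2f=|\sqrt{u}\,y'|^2.
$$
The function $g:=|z'|^2$ vanishes only on $\{f=0\}$, so it is not a zero divisor. This proves the first assertion of the theorem.

\smallskip
\noindent{\sc Step 4.} \emph{Counting squares.} The function $g^2f$ is a product of two sums of $2^n$ squares of $\an(X)$, hence a sum of $4^n$ squares. If $n\leq3$, it is a sum of $2^n$ squares by the classical identities for $2$, $4$ and $8$ squares. This is (ii).

By Pfister's multiplicative formulas, $g^2f$ is a sum of $2^n$ squares in the field $\mer(X_i)$ for each irreducible component $X_i$ of $X$. Hence $f$ is a sum of $2^n$ squares in $\mer(X)=\prod_i\mer(X_i)$. Finally, a sum of squares of $\mer(X)$ becomes a positive semidefinite analytic function after multiplication by the square of a common denominator, so $p(\mer(X))\leq2^n$. This is (i).
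\qed

\end{document}
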